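\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE\bfseries Infinitely many stable Ricci solitons in dimension four}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For every large multiple $N$ of four, we find a closed Einstein four-manifold of positive scalar curvature with fundamental group $\Z_N$ which is strictly stable for Perelman's entropy. Each of them is the singularity model of an open set of Ricci flows. Their universal covers are connected sums of $N/2-1$ copies of $S^2\times S^2$ and have generic holonomy. Hamilton's conjectured classification of stable positive Einstein four-manifolds therefore fails, even up to coverings and finitely many exceptions. The examples are non-orientable.
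\end{abstract}

\section{Introduction}
A metric $g$ on a closed manifold is a shrinking Ricci soliton if
\[
\ric_g+L_Xg=\Lambda g
\]
for a vector field $X$ and a constant $\Lambda>0$. Einstein metrics of positive scalar curvature are the basic examples. Shrinking solitons model singularities of the Ricci flow, and they are the critical points of Perelman's entropy $\nu$ \cite{Per02}. Only the stable ones are expected to arise from generic initial data.

\begin{defn}
A compact shrinking soliton is \emph{linearly stable} if $\nu''\le0$. It is \emph{strictly linearly stable} if, in addition, the null space of $\nu''$ is spanned by $g$ and its Lie derivatives. It is \emph{dynamically stable} if all volume-normalized Ricci flows with initial data near $g$ are immortal and converge, modulo diffeomorphism, to solitons near $g$.
\end{defn}

Kr\"oncke \cite{Kro15} proved that local maxima of $\nu$ are dynamically stable, and that an ancient flow emerges from every other compact shrinking soliton. This raises the problem of finding the local maxima. It is most pressing in dimension four, where the new positive Einstein metrics of Ozuch \cite{Ozu26}, Li--Sun \cite{LS26}, Broder--Lafuente \cite{BL26} and Chu--Stern \cite{CS26} occur on infinitely many manifolds. A classification of all solitons now seems out of reach, while stable ones are expected to be scarce (see \cite{KO26}).

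The precise expectation is a conjecture made by Hamilton in 2004 \cite[Conjecture 1]{CZ24}: \emph{the only linearly stable positive Einstein four-manifolds are $S^4$ and $\CP^2$.} There is considerable evidence for it. Compact K\"ahler solitons with $h^{1,1}>1$ are unstable \cite{CHI04,HM11}. So are the Page and Chen--LeBrun--Weber metrics \cite{BO} and Ozuch's metrics on $\#_k(S^2\times S^2)$ \cite[Proposition 6.3]{Ozu26}. Some allowance has to be made for quotients. The space $\R P^4$ is stable, and the free isometry $(x,y)\mapsto(y,-x)$ reverses the sign of the unstable direction of $S^2\times S^2$. These spaces are locally symmetric, and one might still hope for a finite list. We show that there is none.

\begin{thm}[Linear stability]\label{main}
For every sufficiently large $N\in4\Z$, there is a closed four-manifold $(X_N,g_N)$ with $\ric=3g_N$ which is strictly linearly stable. Its fundamental group is $\Z_N$. Its universal cover is diffeomorphic to $\#_{N/2-1}(S^2\times S^2)$, has holonomy $SO(4)$, and is not half conformally flat.
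\end{thm}

\begin{thm}[Dynamical stability]\label{dynamic}
The metric $g_N$ is a local maximum of $\nu$. Every volume-normalized Ricci flow starting in a suitable $C^\infty$-neighbourhood of $g_N$ converges, modulo diffeomorphism, to a multiple of $g_N$.
\end{thm}

Thus infinitely many compact four-dimensional singularity models, with pairwise non-homeomorphic universal covers, cannot be perturbed away. To our knowledge, these are the first stable compact shrinking solitons in dimension four which are not locally symmetric. The manifolds $X_N$ are non-orientable, and the proof uses this in an essential way. Hamilton's conjecture restricted to orientable manifolds is not decided here.

The main step concerns the Ricci-flat space which bubbles off as $N\to\infty$.

\begin{thm}\label{flat}
There is a complete Ricci-flat four-manifold with restricted holonomy $SO(4)$ whose Lichnerowicz Laplacian is nonnegative on all compactly supported symmetric $2$-tensors.
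\end{thm}

This space is a quotient of the periodic black hole of Myers \cite{Mye87} and Korotkin--Nicolai \cite{KN94}. What is new in our theorems is stability. We expect the universal covers of $(X_N,g_N)$ to be among the metrics of \cite{Ozu26,LS26,BL26,CS26}, and we claim no novelty for their existence. We include a construction because we need their symmetries and their asymptotics.

The universal cover of $X_N$ carries a $T^2$-action whose orbit space is an $N$-gon. In Section \ref{invariant}, we show that an invariant deformation can only destabilize by changing the conformal type of this polygon. The deck group permutes the vertices cyclically and so forbids such a change. In Section \ref{frequency}, we reduce all other Fourier modes of the Ricci-flat model to the invariant one. Sections \ref{gluing} and \ref{final} contain the construction of $g_N$ and the proofs of the first two theorems.

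\section{Notation and conventions}
We write $\Delta=\tr\nabla^2$, $\delta=-\dive$, $\delta^*\omega=\frac12L_{\omega^\sharp}g$ and $\beta h=\delta h+\frac12d\tr h$. The curvature acts on symmetric $2$-tensors with the sign for which $\mathring Rg=\ric$. We put
\[
\Delta_E=\nabla^*\nabla-2\mathring R,\qquad Q(h)=\int|\nabla h|^2-2\langle\mathring Rh,h\rangle .
\]
A TT-tensor is a trace-free and divergence-free symmetric $2$-tensor. Volume elements are omitted.

Let $(M^4,g)$ satisfy $\ric=\Lambda g$. The Lichnerowicz Laplacian is then $\Delta_L=\Delta_E+2\Lambda$, and the linearization of $\ric-\Lambda g$ is $E(h)=\frac12\Delta_Eh-\delta^*\beta h$. The second variation of $-\int(\scal-2\Lambda)$ is
\begin{equation}\label{H}
H(h)=\int\big\langle E(h),h-\tfrac12(\tr h)g\big\rangle
=\tfrac12Q(h)-\int\Big(|\beta h|^2+\tfrac14|d\tr h|^2-\tfrac\Lambda2(\tr h)^2\Big).
\end{equation}
Lie derivatives of $g$ lie in the null space of $H$. If $h$ is TT and $v$ is a function, then
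\begin{equation}\label{conformal}
H(h+vg)=\tfrac12Q(h)-\int\big(3|dv|^2-4\Lambda v^2\big).
\end{equation}
Constants $c,C>0$ may change from line to line and never depend on $N$.

\section{The periodic model}\label{model}
Let $r>0$, $z\in\R$ and $t,\theta\in\R/2\pi\Z$. By Weyl's classical equations, the metric
\[
g=e^{2\kappa}(dr^2+dz^2)+r(e^udt^2+e^{-u}d\theta^2)
\]
is Ricci-flat if and only if $u(r,z)$ is harmonic as an axisymmetric function on $\R^3$ and
\begin{equation}\label{weyl}
\kappa_r=-\frac1{4r}+\frac r4(u_r^2-u_z^2),\qquad\kappa_z=\frac r2u_ru_z .
\end{equation}
Harmonicity of $u$ makes \eqref{weyl} integrable. With the Bessel function $K_0$, we take
\[
u=-\frac4\pi\sum_{j\ge1\text{ odd}}\frac1jK_0(\pi jr)\sin(\pi jz).
\]
This is the most symmetric member of the family in \cite{Mye87,KN94}. We have $u(r,-z)=-u(r,z)$ and $u(r,1-z)=u(r,z)$. Hence $\kappa$ is even and $1$-periodic in $z$.

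Let us check that $g$ extends smoothly over $r=0$. Write $z+ir=\frac12(y+ix)^2$ with $x,y>0$. The flat metric of $\mathbb C^2$ corresponds to $u_0=\log(x/y)$ and $e^{-2\kappa_0}=x^2+y^2$. The distributional Laplacians of $u$ and $u_0$ are the line densities $2\pi\,\mathrm{sgn}(\sin\pi z)$ and $2\pi\,\mathrm{sgn}(z)$ on the axis. So $\tilde u=u-u_0$ is a smooth function of $(r^2,z)$ for $|z|<1$, and $\tilde u(0,0)=0$. For $\tilde\kappa=\kappa-\kappa_0$, equation \eqref{weyl} gives
\[
2\,d\tilde\kappa=(y\tilde u_r+x\tilde u_z)dx+(y\tilde u_z-x\tilde u_r)dy+\tfrac r2(\tilde u_r^2-\tilde u_z^2)dr+r\tilde u_r\tilde u_z\,dz .
\]
Thus $\tilde\kappa$ is smooth in $(x^2,y^2)$. We normalize it to vanish at the origin. Then $2\tilde\kappa=\tilde u$ on $\{x=0\}$ and $2\tilde\kappa=-\tilde u$ on $\{y=0\}$. This says that
\[
g=e^{2\tilde\kappa}(dx^2+dy^2)+e^{\tilde u}x^2dt^2+e^{-\tilde u}y^2d\theta^2
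\]
is smooth in the coordinates $(xe^{it},ye^{i\theta})$. The isometry
\[
\tau(t,\theta,z)=(\theta,t,z+1)
\]
carries this conclusion along the whole axis. Let $G$ be the group generated by the torus $T^2$ of translations in $(t,\theta)$, by $\tau$, and by the reflections $t\mapsto-t$ and $z\mapsto1-z$. We denote by $(Z,g)$ the complete Ricci-flat manifold obtained by taking $z\in\R/2\Z$.

Up to an error which is $O(e^{-2r})$ with all derivatives, the end of $Z$ carries the Kasner metric
\[
g_K=c_0^2r^{-1/2}(dr^2+dz^2)+r(dt^2+d\theta^2),\qquad c_0>0 .
\]
Put $\rho=(1+r^2)^{3/8}$. After unwrapping $t,\theta,z$ on the end, $g$ has bounded geometry at scale $\rho$. Interior elliptic estimates are always applied on these covers. A tensor has \emph{order} $p$ if $|\nabla^jh|=O(r^p\rho^{-j})$ for all $j$ as $r\to\infty$. It is \emph{decaying} if it has negative order, and \emph{rapid} if it has every order. On the end, $\bar h$ denotes the average of $h$ over the translations in $t,\theta,z$.

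\begin{lem}\label{average}
If $h$ has finite order, then $h-\bar h$ is rapid.
\end{lem}
\begin{proof}
Each $Y\in\{\partial_t,\partial_\theta,\partial_z\}$ satisfies $|\nabla^jY|=O(r^{-1/4}\rho^{1-j})$. So $L_Y$ lowers the order by $1/4$. On the other hand, $h-\bar h$ is bounded by the iterated derivatives of $h$ of any fixed degree along these periodic fields. The same applies to its covariant derivatives.
\end{proof}

\begin{lem}\label{homogeneous}
Suppose that $ds^2+f_1(s)^2(dt^2+d\theta^2)+f_2(s)^2dz^2$ is Einstein with constant $\Lambda$, and put $l_i=f_i'/f_i$. In the orthonormal frame along $s,t,\theta,z$, let
\[
h=\mathrm{diag}(p_2+2p_1,\,-p_2,\,-p_2,\,p_2-2p_1),\qquad p_i=p_i(s).
\]
Then
\[
|\nabla h|^2-2\langle\mathring Rh,h\rangle=|h'|^2+8l_1^2(p_1+2p_2)^2+8(l_1+2l_2)^2p_1^2+2\Lambda|h|^2 .
\]
\end{lem}
\begin{proof}
Orthogonal planes have equal sectional curvature. So the $t\theta$- and $sz$-planes have curvature $-l_1^2$, the other coordinate planes have curvature $-l_1l_2$, and $\Lambda=-l_1^2-2l_1l_2$. Now combine $|h|^2=8p_1^2+4p_2^2$ with
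\[
|\nabla h|^2=|h'|^2+16l_1^2(p_1+p_2)^2+32l_2^2p_1^2,\qquad
\langle\mathring Rh,h\rangle=4l_1^2(2p_1^2-p_2^2)+8l_1l_2p_2^2 .\qedhere
\]
\end{proof}

The average of a $G$-invariant tensor is diagonal with equal $t$- and $\theta$-entries, so it is a function of $\sigma=\log r$ with values in $\R^3$. For $g_K$ we have $s=\frac43c_0r^{3/4}$ and $l_1=-2l_2=2/(3s)$. By Lemma \ref{homogeneous}, and by treating the trace separately, the operator of $g_K$ acts on such functions by
\begin{equation}\label{neck}
\tfrac9{16}s^2\Delta_E=-\partial_\sigma^2+\mathcal V ,
\end{equation}
where $\mathcal V$ is a constant symmetric matrix with eigenvalues $0,0,\frac94$.

We finally define the closed manifolds. For $N\in4\Z$ positive, take a region $\{r\le R\}$ of the model with $z\in\R/N\Z$. Attach $D^2\times T^2$ so that $2\pi z/N$ is the angle on $D^2$. The result $M_N$ carries an action of $G$, and $M_N/T^2$ is an $N$-gon. The closure of $\{t=0\}$ is a three-sphere with $N/2$ balls removed, and the $t$-circle collapses over its boundary. Therefore $M_N\cong\#_{N/2-1}(S^2\times S^2)$.

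\begin{lem}\label{free}
The element $\gamma(t,\theta,z)=(\theta+\frac{2\pi}N,\,t+\frac{2\pi}N,\,z+1)$ of $G$ generates a free action of $\Z_N$ on $M_N$.
\end{lem}
\begin{proof}
Clearly $\gamma^N=1$. For $0<j<N$, a fixed point of $\gamma^j$ lies on $\{0\}\times T^2$. If $j$ is even, $\gamma^j$ is a nontrivial translation of this torus. If $j$ is odd, it changes $t+\theta$ by $4\pi j/N$, which is not in $2\pi\Z$.
\end{proof}
We put $X_N=M_N/\langle\gamma\rangle$. Note that $\gamma$ reverses the orientation.

\section{Invariant deformations}\label{invariant}
In this section, $g$ is either the metric of $Z$ or a $G$-invariant Einstein metric on $M_N$ with $\Lambda>0$. Because of the reflections in $t$ and $\theta$, it has the form
\[
g=g_B+V^2dt^2+W^2d\theta^2 ,
\]
where $B$ is the orbit space. Put $e_t=Vdt$ and $e_\theta=Wd\theta$. The two reflections split the $T^2$-invariant tensors into four mutually $H$-orthogonal classes. We call a tensor \emph{even} if both reflections fix it.

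The fixed set $F$ of $(t,\theta)\mapsto(-t,-\theta)$ is a smooth surface made of four copies of $B$, which are permuted by the half-turns in $T^2$. By Whitney's theorem on even functions, smooth functions and vector fields on $F$ which are invariant under the half-turns extend smoothly and $T^2$-invariantly. For the same reason, if $h$ is smooth and invariant, then $V^{-2}h(\partial_t,\partial_t)$ and $W^{-2}h(\partial_\theta,\partial_\theta)$ are smooth. So is the $1$-form $\eta$ below.

\begin{lem}\label{sectors}
Let $h$ be smooth and $T^2$-invariant, and decaying in the case of $Z$.
\begin{itemize}
\item[(i)] If $h=\psi(e_t\otimes e_\theta+e_\theta\otimes e_t)$, then $H(h)=\int|d\psi|^2+|d\log(V/W)|^2\psi^2$.
\item[(ii)] If $h=V^2(dt\otimes\eta+\eta\otimes dt)$ for a $1$-form $\eta$ on $B$, then $H(h)=\int V^2|d\eta|^2$. The same holds for $\theta$ and $W$.
\item[(iii)] If $h=\varphi g_B+w(e_t^2-e_\theta^2)$, then $H(h)=\int|dw|^2+2\Lambda\varphi^2$.
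\end{itemize}
\end{lem}
\begin{proof}
In case (i), $h$ is TT by symmetry. We have $\mathring Rh=\langle d\log V,d\log W\rangle h$ and
\[
|\nabla h|^2=2|d\psi|^2+2\psi^2(|d\log V|^2+|d\log W|^2).
\]
In case (ii), replacing $dt$ by $dt+\varepsilon\eta$ preserves the volume form and lowers the scalar curvature by $\frac12\varepsilon^2V^2|d\eta|^2$.

For (iii), recall that for any metric of the above form, the Ricci curvatures along $e_t$ and $e_\theta$ have sum $-\Delta_B(VW)/(VW)$ and difference $-\Delta\log(V/W)$. The variation $h$ fixes $VW$ and the conformal class of $g_B$. So the corresponding entries of $E(h)$ have sum $-2\Lambda\varphi$ and difference $-\Delta w$. Since
\[
h-\tfrac12(\tr h)g=w(e_t^2-e_\theta^2)-\varphi(e_t^2+e_\theta^2),
\]
the claim follows from \eqref{H}.
\end{proof}

Formula (iii) is a relative of Brill's mass formula \cite{Bri59}. Suppose that $h$ is even and that $\zeta$ is an invariant vector field on $F$ such that $(h-L_\zeta g)|_F$ is a multiple of $g|_F$. Cancelling the trace along the orbits, we obtain a smooth function $v$ with
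\begin{equation}\label{normalform}
h+vg-L_\zeta g=\varphi g_B+w(e_t^2-e_\theta^2).
\end{equation}
It remains to see when $\zeta$ exists.

\begin{prop}\label{closedinv}
Let $g$ be a $G$-invariant Einstein metric on $M_N$ with $\Lambda>0$. Then $Q(h)>0$ for every nonzero TT-tensor $h$ which is invariant under $T^2$ and $\tau$.
\end{prop}
\begin{proof}
The two classes in Lemma \ref{sectors}(ii) are exchanged by $\tau$, and the other two classes are preserved. In case (i), $H(h)>0$ unless $h=0$. In case (ii), $H(h)=0$ gives $\eta=df$, because $B$ is a disc. Then $h=L_{f\partial_t}g$, and a TT Lie derivative vanishes.

Let $h$ be even. Decompose the trace-free part of $h|_F$ equivariantly into the trace-free part of some $L_\zeta g$ and the real part of a holomorphic quadratic differential. This differential descends to the double of $B$, with at most simple poles at the $N$ vertices. On this sphere, $\tau$ acts as a rotation of order $N$ which permutes the vertices transitively. Dividing by $\tau$, we get a quadratic differential on the sphere with at most three poles, all simple. It must vanish, so \eqref{normalform} holds.

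Let $v_0$ be the mean value of $v$. Integrating the trace of \eqref{normalform} shows that $\varphi$ has mean value $2v_0$. By the Lichnerowicz bound $\lambda_1\ge4\Lambda/3$ and \eqref{conformal},
\[
\int|dw|^2+2\Lambda\varphi^2=H(h+vg)\le\tfrac12Q(h)+4\Lambda\int v_0^2\le\tfrac12Q(h)+\Lambda\int\varphi^2 .
\]
If $Q(h)\le0$, then $\varphi=0$ and $w$ is constant. Since $\tau^*w=-w$, we get $h=L_\zeta g-vg$, and so $h=0$.
\end{proof}

On $Z$, let $\mathcal E$ be the space of symmetric $2$-tensors with $\int|\nabla h|^2+\rho^{-2}|h|^2<\infty$. Since $\rho^{-2}d\mathrm{vol}$ is comparable to $dr/r$ on the end, $\mathcal E$ contains the decaying tensors. Smooth compactly supported tensors are dense in $\mathcal E$, and the last expression in \eqref{H} is continuous on it. We have
\[
H(h+vg)=H(h)-\int\big(2\langle dv,d\tr h+\delta h\rangle+3|dv|^2\big).
\]
Let $\Pi$ be the $L^2$-projection onto the closure of $dC^\infty_c(Z)$. Then
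\[
\hat H(h):=\sup_{vg\in\mathcal E}H(h+vg)=H(h)+\tfrac13\|\Pi(d\tr h+\delta h)\|_{L^2}^2
\]
is a continuous $G$-invariant quadratic form on $\mathcal E$. It agrees with $H(h)$ whenever the linearized scalar curvature $\delta(d\tr h+\delta h)$ vanishes weakly.

\begin{prop}\label{index}
On the $T^2$-invariant tensors in $\mathcal E$, the form $\hat H$ is not negative definite on any two-dimensional subspace. It is nonnegative on those which are also $\tau$-invariant.
\end{prop}
\begin{proof}
By density, we may consider smooth compactly supported $h$. By Lemma \ref{sectors}, removing the three non-even components does not increase $\hat H$, so let $h$ be even.

In the coordinate $\omega=z+ir$, the equation for $\zeta$ reads $\partial_{\bar\omega}\zeta=\mu$, where $\mu$ is the trace-free part of $h|_B$. Extend $\mu$ to $\mathbb C/2\Z$ by $\mu(\bar\omega)=\overline{\mu(\omega)}$. It is bounded, compactly supported, and smooth away from $0$ and $1$. Convolution with the Cauchy kernel $\frac12\cot(\pi\omega/2)$ gives a solution $\zeta$ with the same reflection symmetry. It is H\"older continuous with every exponent below one, and it converges exponentially to a constant as $r\to\infty$.

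The real number $\ell(h)=\zeta(1)-\zeta(0)$ is linear in $h$. It vanishes if $h$ is $\tau$-invariant, because $\zeta$ is then $1$-periodic. Suppose that $\ell(h)=0$, and subtract a real constant so that $\zeta(0)=\zeta(1)=0$. In the smooth coordinate $\sqrt{2\omega}$ on $F$, the field $\zeta$ is bounded, and off the origin it solves a $\bar\partial$-equation with smooth right-hand side. So it is smooth there, and likewise at $\omega=1$. Thus \eqref{normalform} holds with all terms decaying, and
\begin{equation}\label{brill}
\hat H(h)\ge H(h+vg)=\int|dw|^2\ge0 .
\end{equation}
Every two-dimensional subspace meets the kernel of $\ell$ nontrivially.
\end{proof}

\begin{lem}\label{nokernel}
A $G$-invariant tensor $h$ of order $-3/2$ on $Z$ with $\Delta_Eh=0$ vanishes.
\end{lem}
\begin{proof}
Both $\tr h$ and $\delta h$ tend to zero and are annihilated by $\nabla^*\nabla$. So $h$ is TT by the maximum principle, and $E(h)=0$. The preceding proof applies, because $\mu=O(r^{-3/2})$ is integrable. Separating the Fourier modes in $z$, we see that $\zeta$ is the sum of a rapid term and a bounded function of $r$ whose derivative has order $-3/2$. So $L_\zeta g$ again decays.

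Comparing \eqref{conformal} and \eqref{brill} gives $v=w=0$. Then $E(\varphi g_B)=0$, and the linearization of \eqref{weyl} gives $d\varphi=0$. Hence $\varphi=0$ and $h=L_\zeta g$. Finally,
\[
\int_{r\le R}|h|^2=2\int_{r=R}h\Big(\zeta,\frac{\nabla r}{|\nabla r|}\Big)=O(R^{3/4}R^{-3/2}R^{-1/4})\to0 .\qedhere
\]
\end{proof}

\section{Deformations of nonzero frequency}\label{frequency}
For integers $a,b\ge0$, a real tensor on $Z$ has \emph{frequency} $(a,b)$ if $L_{\partial_t}^2h=-a^2h$ and $L_{\partial_\theta}^2h=-b^2h$. We show that $\hat H\ge0$ for every frequency $(a,b)\neq(0,0)$. We regard $t$ as time and split $H$ into a potential and a kinetic part. This is modelled on the canonical energy of Lorentzian black holes \cite{HW13}, whose kinetic part is positive by \cite{PW15}. The additional point here is that the kinetic part pays for a displacement of the horizon as soon as $a\ge1$.

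Write $g=V^2dt^2+q$, where $q$ is the metric on the closure $\Sigma$ of $\{t=0\}$. The boundary $\Gamma=\{V=0\}$ is a totally geodesic two-sphere with inner unit normal $n=\nabla V$. Operators on $\Sigma$ refer to $q$. The static equations are
\[
\scal_q=0,\qquad DV=0,\qquad\text{where } Dw:=\nabla^2w-w\,\ric_q .
\]
We call a function \emph{asymptotically constant} if it differs from a constant by a rapid function.

\begin{lem}\label{laplace}
Let $\phi$ be a rapid function on $\Sigma$ and $f\in C^\infty(\Gamma)$. The equation $\Delta w=\phi$ has a unique asymptotically constant solution with $w|_\Gamma=f$. If $\int_\Sigma\phi+\int_\Gamma f=0$, it has a unique rapid solution with $\partial_nw=f$.
\end{lem}
\begin{proof}
Radial integration bounds $\int\rho^{-4}w^2$ by $C\int|dw|^2+C\int_{r\le1}w^2$. So minimization produces solutions of finite Dirichlet energy. They are smooth up to $\Gamma$, and they have finite order by interior estimates. By Lemma \ref{average}, $w-\bar w$ and $\bar w_{rr}+\bar w_r/(2r)$ are rapid. Thus $w=c_1+c_2\sqrt r$ up to a rapid term, and finiteness of the energy forces $c_2=0$. In the Neumann problem, we subtract $c_1$. Uniqueness follows by integration by parts.
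\end{proof}

For a variation $k$ of $q$, let $P(k)$ be the variation of the scalar curvature. Its formal adjoint is $P^*w=Dw-(\tr Dw)q$. Let
\[
m(k)=\tfrac12\tr_\Gamma(\nabla_nk)-\dive_\Gamma\big(k(n,\cdot)|_{T\Gamma}\big)
\]
be the variation of the mean curvature $\dive n$ of $\Gamma$. Two integrations by parts give
\begin{equation}\label{green}
\int_\Sigma wP(k)-\langle k,P^*w\rangle=\int_\Gamma2w\,m(k)-(\tr_\Gamma k)\,\partial_nw ,
\end{equation}
provided there is no contribution from infinity. For a vector field $X$, we have
\[
P(L_Xq)=0,\qquad m(L_Xq)=J\langle X,n\rangle,\qquad J:=-\Delta_\Gamma-\ric_q(n,n).
\]
By the Gauss equation, $J1$ is the Gauss curvature of $\Gamma$, so $\int_\Gamma J1=4\pi$. We also put
\[
[K,K']=\int_\Sigma V\big(\langle K,K'\rangle-\tr K\tr K'\big).
\]

\begin{lem}[Kinetic energy]\label{kinetic}
Let $K$ be rapid with $P(VK)=0$, and let $\varphi\in C^\infty(\Gamma)$. Let $w$ be asymptotically constant with $\Delta w=\tr K$ and $w|_\Gamma=\varphi$. Then
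\[
[K,K]=\int_\Sigma V|K-Dw|^2-\int_\Gamma\big(4\varphi\,m(VK)+\varphi J\varphi\big).
\]
In particular, $J\ge0$.
\end{lem}
\begin{proof}
The field $X_w=V\nabla w-w\nabla V$ satisfies $L_{X_w}q=2VDw$, and its normal component on $\Gamma$ is $-\varphi$. So $P(VDw)=0$ and $m(VDw)=-\frac12J\varphi$. Apply \eqref{green} to $k=VK$ and to $k=VDw$. In the second case, the boundary term at infinity is $O(\rho^{-2})$. We obtain
\[
[K,Dw]=-2\int_\Gamma\varphi\,m(VK),\qquad[Dw,Dw]=\int_\Gamma\varphi J\varphi .
\]
Now expand $[K-Dw,K-Dw]$ and use that $K-Dw$ is trace-free. The last assertion is the case $K=0$.
\end{proof}

With $V$ fixed, consider the functional
\[
\mathcal F(\tilde q)=-\int_\Sigma V\scal_{\tilde q}\,d\mathrm{vol}_{\tilde q}-2\,\mathrm{area}_{\tilde q}(\Gamma)
\]
on rapid perturbations of $q$. By \eqref{green} with $w=V$, the metric $q$ is critical. Let $U$ be the Hessian of $\mathcal F$ at $q$. If $X$ has compact support, then
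\[
\mathcal F'_{\tilde q}(L_X\tilde q)=\int_\Sigma\scal_{\tilde q}\,X(V)-2\int_\Gamma(\dive\tilde n)\,\tilde q(X,\tilde n).
\]
Differentiating this in $\tilde q$ shows that, if $P(k)=0$,
\begin{equation}\label{shift}
U(k+L_Xq)=U(k)-\int_\Gamma\big(4f\,m(k)+2fJf\big)=:U(k;f),\qquad f=\langle X,n\rangle .
\end{equation}

We need variations which are only Lipschitz along $\Gamma$. Call a tensor $h$ on $Z$ \emph{admissible} if it is continuous, smooth away from $\Gamma$, and its components in a smooth frame are smooth up to $\Gamma$ in normal polar coordinates. It induces on $\Sigma$ a $t$-dependent tensor $k=h|_{T\Sigma}$ and a vector field $Y$, dual to $h(\partial_t,\cdot)|_{T\Sigma}$, which vanishes on $\Gamma$. The variation of the second fundamental forms of the slices $\{t=\mathrm{const}\}$ is
\begin{equation}\label{K}
K=\frac1{2V}(\partial_tk-L_Yq).
\end{equation}
It is smooth up to $\Gamma$, since the components of $\nabla h$ are.

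\begin{lem}\label{adm}
If $h$ is admissible and rapid, and $P(k)=0$ for all $t$, then
\[
H(h)=\int_0^{2\pi}\big(U(k)+2[K,K]\big)\,dt .
\]
\end{lem}
\begin{proof}
For $\tilde g=g+\varepsilon h$, let $\tilde q$, $\tilde K$, $e$ and $\tilde V=|dt|_{\tilde g}^{-1}$ be the induced metric, second fundamental form, unit normal and lapse of the slices. The Gauss and Riccati equations give
\[
\scal_{\tilde g}=\scal_{\tilde q}+(\tr\tilde K)^2-|\tilde K|^2+2\dive(\nabla_ee-e\dive e).
\]
The flux of the last vector field at infinity is independent of $\varepsilon$. Near $\Gamma$, freezing the coefficients of $\tilde g$ at the nearest point of $\Gamma$ changes this field by $O(1)$. For the frozen metric, the slices are half-spaces with a common boundary, and the field is minus the gradient of the logarithm of the distance to that boundary. So the flux into $\Gamma$ is $2\pi\,\mathrm{area}_{\tilde g}(\Gamma)$, and
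\[
-\int_Z\scal_{\tilde g}=\mathrm{const}+\int_0^{2\pi}\Big(\int_\Sigma\tilde V\big(|\tilde K|^2-(\tr\tilde K)^2-\scal_{\tilde q}\big)-2\,\mathrm{area}_{\tilde q}(\Gamma)\Big)dt .
\]
Differentiate twice at $\varepsilon=0$. The left side gives $H(h)$, because $h$ is Lipschitz and $\Gamma$ has codimension two. On the right side, the variations of $\tilde V$ only multiply $P(k)$ and $\scal_q$, which vanish.
\end{proof}

\begin{lem}[Potential energy]\label{potential}
Let $k$ be a rapid tensor on $\Sigma$ with $P(k)=0$ and $\theta$-frequency $b$. If $b\ne0$, assume that $\hat H\ge0$ for the frequency $(0,b)$. Then there is $f\in C^\infty(\Gamma)$ of $\theta$-frequency $b$ with $U(k;f)\ge0$.
\end{lem}
\begin{proof}
We complete $k$ to a variation of $g$. Consider the linearizations of the conditions $\Delta V=0$ on $\Sigma$ and $|\nabla V|=1$ on $\Gamma$:
\[
\Delta\dot V=\dive\big(k(\nabla V)-\tfrac12(\tr k)\nabla V\big),\qquad\partial_n\dot V=\tfrac12k(n,n).
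\]
Their compatibility condition is $\int_\Gamma\tr_\Gamma k=0$, which holds by \eqref{green} with $w=V$. Let $\dot V$ be the rapid solution plus a constant $c$, where $c=0$ if $b\ne0$. Put $f=-\dot V|_\Gamma$.

Choose a compactly supported field $X$ of $\theta$-frequency $b$ with $X=fn$ on $\Gamma$. Prescribe $\nabla_nX$ so that $k_*=k+L_Xq$ satisfies $k_*(n,\cdot)=0$ on $\Gamma$. Then $V_*=\dot V+X(V)$ satisfies $V_*=0$ and $\partial_nV_*=\frac12k_*(n,n)=0$ on $\Gamma$. Hence
\[
h_*=2VV_*\,dt^2+k_*
\]
is admissible, and it has order $-1/2$ at infinity.

A static metric has scalar curvature $\scal_q-2\Delta V/V$. So the linearized scalar curvature of $h_*$ vanishes away from $\Gamma$, and thus weakly on $Z$. Cutting off $V_*$ at infinity and using Lemma \ref{adm}, we find
\[
\hat H(h_*)=H(h_*)=2\pi U(k;f).
\]
This proves the lemma if $b\ne0$.

Let $b=0$. We may choose $X$ linearly in $(k,c)$, so that $h_*=h_0+ch_1$ with $T^2$-invariant $h_0$ and $h_1$. Here
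\[
\hat H(h_1)=2\pi U(0;-1)=-16\pi^2<0 .
\]
If $\hat H(h_0+ch_1)$ were negative for all $c$, then $\hat H$ would be negative definite on a two-dimensional space. This contradicts Proposition \ref{index}.
\end{proof}

\begin{thm}\label{modes}
Let $(a,b)\ne(0,0)$. Then $\hat H\ge0$ on the tensors of frequency $(a,b)$ in $\mathcal E$. Moreover, a rapid TT-tensor $h$ of this frequency with $\Delta_Eh=\lambda h$ and $\lambda\le0$ vanishes.
\end{thm}
\begin{proof}
We first treat the frequencies $(a,0)$. Applying $\tau$, we obtain the frequencies $(0,b)$, and then we treat the remaining ones. So we may assume that $a\ge1$ and that Lemma \ref{potential} applies. By density, let $h$ be smooth and rapid.

The restriction of $h$ to $T\Gamma$ is unchanged by the rotations in $t$, so it vanishes. For $k_0=h|_{T\Sigma}$, equation \eqref{green} thus gives $\int_\Sigma VP(k_0)=0$. For each $t$, solve
\[
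2\Delta v=P(k_0),\qquad v|_\Gamma=0
\]
by Lemma \ref{laplace}. Green's formula gives $0=\int_\Sigma V\Delta v=-\mathrm{area}(\Gamma)\lim_{r\to\infty}v$. So $v$ is rapid, and $h+vg$ is admissible, rapid and of frequency $(a,b)$. Let $k,Y,K$ be its data. Since $P(vq)=-2\Delta v$, we have $P(k)=0$. By \eqref{K}, it follows that $P(VK)=0$ and $m(VK)=\frac12\partial_tm(k)$.

Write $k=k_1\cos at+k_2\sin at$, and choose $f_i$ with $U(k_i;f_i)\ge0$. Put $f=f_1\cos at+f_2\sin at$ and $\varphi=a^{-2}\partial_tf$, so that $\partial_t\varphi=-f$. We combine Lemmas \ref{kinetic} and \ref{adm}, integrate by parts in $t$, and use \eqref{shift}. The result is
\begin{equation}\label{key}
H(h+vg)=\pi\sum_{i=1}^2U(k_i;f_i)+2\int_0^{2\pi}\Big((1-a^{-2})\int_\Gamma fJf+\int_\Sigma V|K-Dw|^2\Big)dt .
\end{equation}
All terms are nonnegative, which proves the first assertion.

Now let $h$ be as in the second assertion, and suppose that $h\neq0$. By \eqref{conformal} and \eqref{key}, we have $\lambda=0$, $v=0$ and $K=Dw$. Thus $E(h)=0$ and $\partial_tk=L_{Y+X_w}q$. Let $X$ be the $t$-antiderivative of $Y+X_w$ with mean zero, so that $k=L_Xq$. The field $\xi=X-wV^{-1}\partial_t$ is bounded on $Z\setminus\Gamma$, and a direct calculation gives
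\[
h-L_\xi g=2V\eta\,dt^2,\qquad\eta=\frac{h(\partial_t,\partial_t)}{2V}-X(V)+\partial_tw .
\]
The part of $E(h-L_\xi g)=0$ tangent to $\Sigma$ says that $D\eta=0$.

In particular, $\eta$ is harmonic of order $0$. It is therefore asymptotically constant, as in Lemma \ref{laplace}. Its limit is zero because $\ric_q$ is not rapid. But $D\eta=0$ implies that $\Theta=\eta^2+\rho^2|d\eta|^2$ satisfies $|d\Theta|\le C\Theta/\rho$. So $\Theta$ cannot be rapid unless it vanishes. Hence $h=L_\xi g$ away from $\Gamma$. Since $\xi$ is bounded and $h$ is rapid and divergence-free, integration by parts gives $\int|h|^2=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
The involution $\tau$ acts freely on $Z$, and we take the quotient. By Proposition \ref{index}, Theorem \ref{modes} and Fourier decomposition, $\hat H\ge0$ on all $\tau$-invariant tensors in $\mathcal E$. If $h$ is trace-free, then \eqref{H} gives
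\[
H(h+vg)=\tfrac12Q(h)-\int\big(|\delta h+dv|^2+2|dv|^2\big).
\]
So $Q(h)\ge2\hat H(h)\ge0$. The trace of a general tensor contributes $\frac14\int|d\tr h|^2$ to $Q$.

A Ricci-flat four-manifold with smaller restricted holonomy is locally half conformally flat. Since $\tau$ reverses the orientation, $Z$ would then be flat, whereas $g_K$ is not.
\end{proof}

\section{Construction of the Einstein metrics}\label{gluing}
We close the end of the model by a toral black hole with positive Einstein constant, in analogy with Anderson's Dehn filling \cite{And06}. Put
\[
r_N=\frac{3N}{8\pi},\qquad\epsilon=\frac{r_N^{-3/4}}{2c_0},\qquad\Psi=1-(r/r_N)^{3/2},
\]
and define, for $0<r\le r_N$ and $z\in\R/N\Z$,
\[
g^{\mathrm{out}}=\epsilon^2\Big(c_0^2r^{-1/2}\big(\Psi^{-1}dr^2+\Psi\,dz^2\big)+r(dt^2+d\theta^2)\Big).
\]
Let $S(s)=\sin^{2/3}(3s/2)$ for $s\in(0,\pi/3]$. With $r=r_NS^2$ and $\phi=2\pi z/N$, we get
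\[
g^{\mathrm{out}}=ds^2+\tfrac49S'^2d\phi^2+\epsilon^2r_NS^2(dt^2+d\theta^2),\qquad S'^2=S^{-1}-S^2 .
\]
This is the toral Kottler metric with $\ric=3g^{\mathrm{out}}$, and it closes smoothly at $s=\pi/3$. After unwrapping and rescaling $t$ and $\theta$, it does not depend on $N$.

Let $\tilde g_N$ be the $G$-invariant metric on $M_N$ which equals $\epsilon^2g$ for $r\le N^{1/3}$ and $g^{\mathrm{out}}$ for $r\ge2N^{1/3}$. In between, we interpolate with a fixed cutoff function of $rN^{-1/3}$. This metric has uniformly bounded geometry at scale $\rho_N=\epsilon\rho$ on local covers. Let $\|\cdot\|_{j,\alpha}$ be the corresponding scale-invariant H\"older norms, for some fixed $\alpha\in(0,1)$. On $\{r\le2N^{1/3}\}$, both $\rho_N^2$ and $\Psi-1$ are $O(1/N)$. Therefore,
\begin{equation}\label{error}
\|\rho_N^2(\ric_{\tilde g_N}-3\tilde g_N)\|_{0,\alpha}\le C/N .
\end{equation}
Let $\mathcal L_N=\Delta_L-6$, taken with respect to $\tilde g_N$, and let $T=\log N$.

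\begin{lem}\label{inverse}
For large $N$ and all $G$-invariant $h$, we have $\|h\|_{2,\alpha}\le CT^2\|\rho_N^2\mathcal L_Nh\|_{0,\alpha}$.
\end{lem}
\begin{proof}
Suppose not. By Schauder estimates, there is a sequence with $\sup|h_N|=1$, $\|h_N\|_{2,\alpha}\le C$ and $\|\rho_N^2\mathcal L_Nh_N\|_{0,\alpha}=o(T^{-2})$. We pass to subsequences freely.

\emph{The neck.} On $1\le r\le r_N/2$, the metric differs from $\epsilon^2g_K$ by $O(\vartheta)$ in the scale-invariant norms, where $\vartheta=e^{-r}+(r/N)^{3/2}$. By \eqref{neck}, the components $y_N(\sigma)$ of $\bar h_N$ satisfy
\begin{equation}\label{ode}
-y_N''+\mathcal Vy_N=o(T^{-2})+O(\vartheta).
\end{equation}
Let $y_N^0$ be the projection of $y_N$ onto $\ker\mathcal V$. Integrating from $r=N^{1/3}$, we find
\[
(y_N^0)'=A'_N/T+o(1/T)+O(\vartheta),\qquad y_N^0=A_N+A'_N\sigma/T+o(1)+O(\vartheta).
\]
As $y_N$ is bounded, the vectors $A_N$ and $A'_N$ are bounded. Call their limits $A$ and $A'$.

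\emph{The outer region.} On $\{s>0\}$, the lifts of $h_N$ converge to a bounded solution of $\Delta_Eh=0$ for $g^{\mathrm{out}}$. By $G$-invariance, $h$ depends only on $s$ and is diagonal with equal $t$- and $\theta$-entries. The volume density is proportional to $\sin3s$.

The trace of $h$ solves $v''+3\cot(3s)v'+6v=0$. This Legendre equation has no nonzero bounded solution, since $6$ is not of the form $9j(j+1)$ with $j\in\Z$. So $h$ is trace-free, and Lemma \ref{homogeneous} gives $\Delta|h|^2\ge12|h|^2$. If $h\ne0$, integration from $s=\pi/3$ gives $\sin(3s)(|h|^2)'\le-c$ for small $s$, which contradicts boundedness. Thus $h=0$. Evaluating $y_N^0$ where $r/N$ is small and fixed, we conclude that
\[
A+A'=0 .
\]

\emph{The inner region.} The tensors $\epsilon^{-2}h_N$ converge on $Z$ to a bounded $G$-invariant solution of $\Delta_Eh_\infty=0$. By Lemma \ref{average} and \eqref{neck}, $h_\infty$ is a constant element of $\ker\mathcal V$ up to a tensor of order $-3/2$. This element is $A$.

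Apply Green's formula to $\epsilon^{-2}h_N$ and $h_\infty$ on $\{r\le N^{1/3}\}\subset Z$. On this set, $\rho^2|\Delta_E(\epsilon^{-2}h_N)|=o(T^{-2})$ and $\int\rho^{-2}=O(T)$. So the interior term is $o(1/T)$. The boundary term is a fixed nonzero multiple of $\langle A,A'\rangle/T+o(1/T)$. Hence $\langle A,A'\rangle=0$, and so $A=A'=0$. By Lemma \ref{nokernel}, $h_\infty=0$.

\emph{Conclusion.} For every fixed large $R$, we have shown that $h_N\to0$ on $\{r\le R\}$ and on $\{r\ge N/R\}$. In between, $|h_N-\bar h_N|\le C/R$ by the gradient bound, and $|y_N^0|\le o(1)+C/R$. The remaining component of $y_N$ obeys the same bound, by the maximum principle applied to \eqref{ode}. This contradicts $\sup|h_N|=1$.
\end{proof}

\begin{thm}\label{existence}
For large $N\in4\Z$, there is a $G$-invariant metric $g_N$ on $M_N$ with $\ric_{g_N}=3g_N$ and $\|g_N-\tilde g_N\|_{2,\alpha}\le CT^2/N$. The diameter of $(X_N,g_N)$ tends to $\pi/3$.
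\end{thm}
\begin{proof}
On $G$-invariant tensors, consider the Ricci--DeTurck operator
\[
\Phi(h)=\ric_{\tilde g_N+h}-3(\tilde g_N+h)+\delta^*_{\tilde g_N+h}\beta_{\tilde g_N}h=\Phi(0)+\tfrac12\mathcal L_Nh+\mathcal R(h).
\]
For small $h$ and $h'$, bounded geometry gives
\[
\|\rho_N^2(\mathcal R(h)-\mathcal R(h'))\|_{0,\alpha}\le C(\|h\|_{2,\alpha}+\|h'\|_{2,\alpha})\|h-h'\|_{2,\alpha}.
\]
The operator $\mathcal L_N$ is elliptic and self-adjoint, so it is invertible on invariant tensors by Lemma \ref{inverse}. Since $T^4/N\to0$, the contraction principle and \eqref{error} give a zero of $\Phi$ with $\|h\|_{2,\alpha}\le CT^2/N$. The metric $g_N=\tilde g_N+h$ is smooth by elliptic regularity. It descends to a shrinking soliton on $X_N$ with $\Lambda=3$.

In $X_N$, the level sets of $r$ have diameter $O(N^{-1/4})$, and the set $\{r\le2N^{1/3}\}$ has diameter $O(N^{-1/2})$. So the diameter of $X_N$ tends to $\pi/3$. Compact shrinking solitons are gradient \cite{Per02}. By Futaki and Sano \cite{FS13}, those which are not Einstein have diameter at least $10\pi/(13\sqrt\Lambda)$. Since $10/(13\sqrt3)>1/3$, the metric $g_N$ is Einstein.
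\end{proof}

\section{Linear and dynamical stability}\label{final}
\begin{prop}\label{TT}
For large $N\in4\Z$, the operator $\Delta_E$ is positive on the TT-tensors of $(X_N,g_N)$.
\end{prop}
\begin{proof}
Suppose that, for a sequence $N\to\infty$, there is a $\gamma$-invariant TT-eigentensor on $M_N$ with eigenvalue $\lambda_N\le0$. Its average over $T^2$ is $\tau$-invariant, so it vanishes by Proposition \ref{closedinv}. Hence the eigentensor has a nonzero complex Fourier component $h_N$ of some weight $(a_N,b_N)\in\Z^2\setminus\{0\}$. This is again a TT-eigentensor. It is invariant under $\gamma^2$, because $\gamma^2$ commutes with $T^2$. So translation by $2$ in $z$ multiplies $h_N$ by
\begin{equation}\label{phase}
\exp\big(-4\pi i(a_N+b_N)/N\big).
\end{equation}
We normalize $\sup|h_N|=1$.

The Killing fields $Y=\partial_t,\partial_\theta$ satisfy $\rho_N^{-1}|Y|+|\nabla Y|\le C(1+r)^{-1/4}$. Expressing $L_Yh_N$ through covariant derivatives, we get
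\begin{equation}\label{confine}
(|a_N|+|b_N|)(1+r)^{1/4}|h_N|\le C\big(\rho_N|\nabla h_N|+|h_N|\big).
\end{equation}
The eigenvalue equation gives
\begin{equation}\label{bochner}
\tfrac12\Delta|h_N|^2\ge|\nabla h_N|^2+\big(|\lambda_N|-C\rho_N^{-2}\big)|h_N|^2 .
\end{equation}
At a maximum point of $|h_N|$, these inequalities bound $r$, $a_N$, $b_N$ and $\epsilon^2\lambda_N$ uniformly.

Along a subsequence, the weight is therefore a constant $(a,b)$, and the factor \eqref{phase} tends to one. The lifts of $\epsilon^{-2}h_N$ to $z\in\R$ converge to a $2$-periodic limit. This is a nonzero bounded TT-tensor $h$ of weight $(a,b)$ on $Z$, with $\Delta_Eh=\lambda h$ and $\lambda\le0$.

By \eqref{confine} and \eqref{bochner}, we have $\Delta|h|^2\ge c\,r^{1/2}\rho^{-2}|h|^2$ for large $r$. On the other hand, $\Delta r^{-p}\le C_p\rho^{-2}r^{-p}$ and $\Delta\log r=0$. Comparing with $C'_pr^{-p}+\varepsilon\log r$ and letting $\varepsilon\to0$, we find $|h|^2=O(r^{-p})$ for every $p$. By interior estimates, $h$ is rapid. Its real and imaginary parts have frequency $(|a|,|b|)$, so they vanish by Theorem \ref{modes}. This is a contradiction.
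\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the second variation formula of Cao, Hamilton and Ilmanen \cite{CHI04} (see also \cite[Section 6]{Kro15}), a positive Einstein metric is strictly linearly stable if $\Delta_E>0$ on TT-tensors and the first nonzero eigenvalue of $-\Delta$ on functions exceeds $2\Lambda$. The first condition is Proposition \ref{TT}. For the second, the estimate of Zhong and Yang \cite{ZY84} for nonnegative Ricci curvature gives
\[
\lambda_1(X_N)\ge\frac{\pi^2}{\mathrm{diam}(X_N)^2}\longrightarrow9>6 .
\]

The topology was determined in Section \ref{model}. Recall that $M_N$ has an orientation-reversing isometry. If it were half conformally flat, it would thus be a round sphere. If it were K\"ahler, it would be K\"ahler for both orientations, and so it would be $S^2\times S^2$. Since $\chi(M_N)=N>4$, both cases are excluded, and $M_N$ is neither reducible nor symmetric. By Berger's classification, its holonomy is $SO(4)$.
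\end{proof}

\begin{proof}[Proof of Theorem \ref{dynamic}]
Kr\"oncke \cite[Sections 5 and 6]{Kro15} showed that a linearly stable compact shrinking soliton whose infinitesimal solitonic deformations are all integrable is a local maximum of $\nu$, and that local maxima are dynamically stable. By Theorem \ref{main}, $g_N$ has no nonzero infinitesimal solitonic deformations, so both results apply. A soliton without such deformations is isolated up to diffeomorphism and scaling \cite[Theorem 3.4]{PS15}. Hence the limit of the flow is homothetic to $g_N$.
\end{proof}

\begin{rem}
The tensor $h_1$ in the proof of Lemma \ref{potential} shows that $Z$ itself is unstable. By Proposition \ref{index}, this instability changes the relative length of two adjacent edges of the orbit space. The generator $\gamma$ rules it out by carrying each edge to the next one, and this is also why $\gamma$ reverses the orientation.
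\end{rem}

\end{document}
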